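\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Claim}{Claim}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cB{{\cal B}} \def\cK{{\cal K}} \def\cM{{\cal M}} \def\cN{{\cal N}}
\def\cO{{\cal O}} \def\cP{{\cal P}} \def\cQ{{\cal Q}} \def\cU{{\cal U}} \def\cX{{\cal X}}
\def\Sing{\operatorname{Sing}} \def\Leb{\operatorname{Leb}} \def\Basin{\operatorname{Basin}}
\def\wh{\widehat} \def\e{\varepsilon} \def\ud{\,{\rm d}} \def\m{{\mathfrak m}}

\begin{document}

\title{Physical measures for all $C^{1+\alpha}$ multi-singular hyperbolic vector fields}
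\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Multi-singular hyperbolicity, a notion due to Bonatti and da Luz, holds on a $C^1$ open and dense set of star vector fields.

We prove that \emph{every} $C^{1+\alpha}$ multi-singular hyperbolic vector field has finitely many physical measures, and that the union of their basins has full volume. Crovisier, Wang, Yang and Zhang had obtained this for the $C^\infty$ vector fields of a $C^1$ open and dense subset. We also prove statistical stability under $C^1$ perturbations. In class $C^1$, we show that for almost every point attracted by a multi-singular hyperbolic set other than a sink, all the limits of the empirical measures are SRB measures.
\end{abstract}
\tableofcontents

\section{Introduction}

Do finitely many invariant measures account for the statistics of almost every orbit of a flow? For $C^2$ uniformly hyperbolic flows they do, by the theorem of Bowen and Ruelle \cite{BR}. Uniform hyperbolicity, however, excludes recurrent regular orbits that accumulate on a singularity, as they do in the Lorenz attractor.

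Two weaker notions allow such orbits. The first is the singular hyperbolicity of Morales, Pacifico and Pujals \cite{MPP}, which requires a dominated splitting of the tangent bundle. The second is the multi-singular hyperbolicity of Bonatti and da Luz \cite{BdL}. It requires no such splitting, and singularities of different indices may lie in one chain recurrence class \cite{dL}. It holds on a $C^1$ open and dense set of \emph{star} vector fields, those whose singularities and periodic orbits are all hyperbolic in a $C^1$ robust way. The purpose of this paper is to extend the theorem of Bowen and Ruelle to the whole multi-singular hyperbolic class.
\medskip

Throughout, $M$ is a closed Riemannian manifold of dimension $d$ and $\cX^1(M)$ is its space of $C^1$ vector fields. The multi-singular hyperbolic ones (Definition~\ref{d.msh}) form an open subset $\cX^*(M)$, see \cite{BdL,CLYZ}. For $X\in\cX^1(M)$ with flow $(\varphi_t)$, let $\cM_x(X)$ be the set of accumulation points of $\frac1t\int_0^t\delta_{\varphi_s(x)}\ud s$ as $t\to+\infty$. The basins of a measure and of an invariant compact set are
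$$\Basin(\mu)=\{x:\cM_x(X)=\{\mu\}\},\qquad \Basin(\Lambda)=\{x:\omega(x)\subset\Lambda\}.$$
The measure $\mu$ is \emph{physical} if $\Leb(\Basin(\mu))>0$. Following \cite{CWYZ}, we call an ergodic measure \emph{SRB} when the sum of its positive Lyapunov exponents is non-zero and equal to its entropy. An invariant measure is SRB when almost every ergodic component is.

\begin{theoremalph}\label{t.A}
Let $X\in\cX^*(M)$ be of class $C^{1+\alpha}$, $\alpha>0$. Then $X$ has only finitely many physical measures $\mu_1,\dots,\mu_k$, and
$$\Leb\Big(M\setminus\bigcup_{i=1}^k\Basin(\mu_i)\Big)=0.$$
They are exactly the ergodic SRB measures and the invariant measures of the sinks.
\end{theoremalph}

Crovisier, Wang, Yang and Zhang \cite[Theorem A]{CWYZ} proved finiteness and full volume under two more assumptions: $X$ is $C^\infty$, and $X$ belongs to a certain $C^1$ open and dense subset of $\cX^*(M)$. Theorem~\ref{t.A} removes both. The measures are moreover statistically stable, even under perturbations that are only $C^1$.

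\begin{theoremalph}\label{t.B}
In the setting of Theorem~\ref{t.A}, let $\cO$ be a weak$*$ neighborhood of the convex hull of $\mu_1,\dots,\mu_k$. Then for every $Y\in\cX^1(M)$ close enough to $X$, Lebesgue almost every $x\in M$ satisfies $\cM_x(Y)\subset\cO$.
\end{theoremalph}

It follows that for all the vector fields of a $C^1$ open and dense subset of $\cX^*(M)$, finitely many attractors attract almost every point (Corollary~\ref{c.open}). For vector fields that are only $C^1$, \cite{CWYZ} gives this on a dense G$_\delta$ set.

In the singular hyperbolic case, physical measures are studied in \cite{APPV,LeY,CYZ,A}, and statistical stability in \cite{A}. For star flows, Pacifico, Yang and Yang \cite{PYY} and Li and Liu \cite{LL} have since treated the equilibrium states of H\"older potentials with a pressure gap at the singularities, on open and dense sets of vector fields. Expansivity properties of multi-singular hyperbolic sets are proved in \cite{WW,PYY,PYYZ}. We do not use these results.
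\medskip

We now describe the proof. In \cite{CWYZ}, smoothness enters through Burguet's entropy bound \cite{Bu}, which rests on Yomdin theory. Genericity serves to show that only singular hyperbolic attractors and sinks have to be considered. We work directly near an arbitrary multi-singular hyperbolic set, and our first step holds in class $C^1$.

\begin{theoremalph}\label{t.C}
Let $X\in\cX^1(M)$ and let $\Lambda$ be a multi-singular hyperbolic set which is not a sink. For Lebesgue almost every $x\in\Basin(\Lambda)$, every measure in $\cM_x(X)$ is an SRB measure. In particular it gives no mass to the singularities.
\end{theoremalph}

Theorem C of \cite{CWYZ} provides one SRB measure on $\Lambda$, when $X$ is $C^\infty$ and the basin has positive volume.

As in \cite{CE,CCE,CYZ}, we compare the volume of Bowen balls with their number. Here the radii are proportional to the speed of the flow. This rescaling goes back to Liao \cite{L}; see \cite{GY,WW}, and \cite{RRW,ZW} for the corresponding entropy and pressure. The volume of a rescaled ball is controlled by the domination in the normal bundle. To count the balls, we refine the blow-up of \cite{LGW,BdL} by recording the logarithm of the speed modulo $1$. Rescaled Bowen balls can then be counted as ordinary Bowen balls of a compact system, and the fibers added over the singularities carry no entropy.

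A weight, which is a form of the reparametrizing cocycle of \cite{BdL}, prevents mass from escaping to the singularities and also provides hyperbolic times. Theorem~\ref{t.A} then follows from compactness and from a density argument in the spirit of \cite{ABV,BV,CYZ}.

\section{Basic properties of multi-singular hyperbolic sets}

At a regular point $x$, let $\cN_x=X(x)^\perp$. The \emph{linear Poincar\'e flow} $\Psi_t\colon\cN_x\to\cN_{\varphi_t(x)}$ is $D\varphi_t$ followed by the orthogonal projection. A \emph{critical element} is a singularity or a periodic orbit. A measure is \emph{regular} if it vanishes on the singular set $\Sing(X)$. We write $\m(A)=\|A^{-1}\|^{-1}$, and $F(r)$ is the closed ball of radius $r$ at $0$ in a normed space $F$.

\subsection{Chain recurrence classes}

Two points are chain equivalent if, for every $\e>0$, each can be joined to the other by an $\e$-pseudo-orbit whose arcs last at least one unit of time. This relation is closed, and its classes are the \emph{chain recurrence classes}. We will not need to know whether they are finite in number, because of the next lemma.

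\begin{Lemma}\label{l.cover}
Let $X\in\cX^1(M)$, and choose an open neighborhood $U_C$ of each chain recurrence class $C$. There are finitely many classes $C_1,\dots,C_m$ such that, for $Y$ close to $X$, each $\omega$-limit set of $Y$ is contained in some $U_{C_i}$.
\end{Lemma}
\begin{proof}
Let $\cK$ be the family of non-empty compact sets contained in a single class of $X$. Since chain equivalence is closed, $\cK$ is compact for the Hausdorff topology. So it is covered by finitely many of the open sets $\{K:K\subset U_C\}$. If $Y_n\to X$, any Hausdorff limit of $\omega$-limit sets of $Y_n$ is chain transitive for $X$, hence belongs to $\cK$. The lemma follows.
\end{proof}

\subsection{Multi-singular hyperbolicity}

We use the definition of \cite{CLYZ}, which is also the one of \cite{CWYZ}.

\begin{Definition}\label{d.msh}
An invariant compact set $\Lambda$ of $X\in\cX^1(M)$ is \emph{multi-singular hyperbolic} if it is a hyperbolic critical element, or if the following three conditions hold. In the latter case we say that it is of \emph{saddle type}.
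\begin{itemize}
\item[\rm(H1)] Over $\Lambda\setminus\Sing(X)$ there is a $\Psi_t$-invariant splitting $\cN^s\oplus\cN^u$, of constant dimensions $s,u\ge1$, which is dominated: $\|\Psi_t|_{\cN^s_x}\|\le\frac12\m(\Psi_t|_{\cN^u_x})$ for some $t>0$ and all $x$.
\item[\rm(H2)] Each singularity $\sigma\in\Lambda$ has an invariant splitting $E^{ss}_\sigma\oplus E^c_\sigma\oplus E^{uu}_\sigma$ of dimensions $s,1,u$. The top exponent $\lambda^{ss}$ on $E^{ss}_\sigma$, the exponent $\lambda^c$ on $E^c_\sigma$ and the bottom exponent $\lambda^{uu}$ on $E^{uu}_\sigma$ satisfy $0<|\lambda^c|<\min(-\lambda^{ss},\lambda^{uu})$. At least one of the manifolds $W^{ss}(\sigma)$, $W^{uu}(\sigma)$ meets $\Lambda$ only at $\sigma$.
\item[\rm(H3)] There are a compact isolating neighborhood $V$ of $\Lambda\cap\Sing(X)$ and $\eta,T_0>0$ such that $\|\Psi_t|_{\cN^s_x}\|<e^{-\eta t}$ and $\m(\Psi_t|_{\cN^u_x})>e^{\eta t}$ whenever $t>T_0$ and $x,\varphi_t(x)\in\Lambda\setminus V$.
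\end{itemize}
The vector field is \emph{multi-singular hyperbolic} if all its chain recurrence classes are.
\end{Definition}

We say that $\sigma$ has \emph{type $+$} if $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$, and then set $E^*_\sigma=E^c_\sigma\oplus E^{uu}_\sigma$. Otherwise $\sigma$ has \emph{type $-$}, and we set $E^*_\sigma=E^{ss}_\sigma\oplus E^c_\sigma$.

The stable manifold of a hyperbolic critical element which is not a sink is an immersed $C^1$ submanifold of positive codimension. Hence it has zero volume.

\subsection{Lyapunov exponents and the entropy formula}\label{ss.exponents}

Let $\Lambda$ be of saddle type, let $f=\varphi_T$ with $T>0$, and let $\mu$ be a regular $f$-invariant probability measure on $\Lambda$. By the ergodic theorem and Poincar\'e recurrence,
\begin{equation}\label{e.coboundary}
\int(g\circ f-g)\ud\mu=0\quad\text{if $g$ is measurable and $g\circ f-g$ is bounded.}
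\end{equation}
The exponent of $f$ along $X$ vanishes by recurrence. The other exponents are those of the quotient cocycle $\Psi_T$. Since $V$ is isolating, almost every flow orbit contains an $f$-recurrent point outside $V$. So by (H3) the exponents are negative on $\cN^s$ and positive on $\cN^u$. Consequently the stable Oseledets space $E^s(x)$ projects isomorphically onto $\cN^s_x$, and the sum $\sum\lambda^+$ of the positive exponents of $f$ satisfies
\begin{equation}\label{e.ruelle}
h_\mu(f)\le\int\sum\lambda^+\ud\mu=\int\log|\det\Psi_T|_{\cN^u}|\ud\mu.
\end{equation}
The inequality is Ruelle's \cite{R}. When it is an equality, we say that $\mu$ \emph{satisfies the entropy formula}.

In that case the average $\bar\mu=\frac1T\int_0^T(\varphi_t)_*\mu\ud t$ is an SRB measure of $X$. Indeed it has the same entropy and the same integrated exponents as $\mu$, so Ruelle's inequality is an equality for almost all its ergodic components. Note also that an ergodic SRB measure has positive entropy, hence is not carried by a critical element.

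\subsection{Invariant manifolds}

We recall what we need from Pesin theory. For items 1 and 2 see \cite[Chapters 7 and 8]{BP} and \cite{PS}. Item 3 is \cite[Theorem A]{LY}, which is valid in class $C^{1+\alpha}$ by \cite{Br}.

\begin{Theorem}\label{t.pesin}
Let $X$ be $C^{1+\alpha}$ and let $\nu$ be an ergodic measure with $s\geq1$ negative exponents, $u\geq1$ positive exponents and one zero exponent. There is an increasing sequence of compact sets $\Gamma_\ell$ (Pesin blocks), whose union has full measure, such that each $\varphi_{[-R,R]}(\Gamma_\ell)$ is contained in some block and:
\begin{enumerate}
\item Each $p\in\Gamma_\ell$ has an $s$-dimensional local stable manifold $W^s_{loc}(p)$, tangent to $E^s(p)$, whose points are forward asymptotic to $p$. It depends continuously on $p\in\Gamma_\ell$ in the $C^1$ topology.
\item Consider two small $C^1$ discs of dimension $u+1$, close to a point of $\Gamma_\ell$ and transverse to these manifolds. The stable holonomy between them is absolutely continuous. Its Jacobian is bounded away from $0$ and $\infty$ in terms of $\ell$ and of a lower bound for the angles of intersection.
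\item If $\nu$ is SRB, its conditional measures along the $u$-dimensional unstable manifolds are absolutely continuous.
\end{enumerate}
\end{Theorem}

\section{Compactification of the rescaled flow}

In this section and the next one we fix $X\in\cX^1(M)$ and a set $\Lambda$ of saddle type. We also fix a compact neighborhood $U_0$ of $\Lambda$ with $U_0\cap\Sing(X)\subset\Lambda$. The letter $U$ denotes open neighborhoods of $\Lambda$ contained in $U_0$. The letter $\cU$ denotes $C^1$ neighborhoods of $X$, so small that the singularities of $Y\in\cU$ in $U_0$ are continuations of those of $\Lambda$. Objects attached to $Y$ carry an index $Y$ when this is needed. We set
$$\cB(Y,U)=\{x:\ \omega_Y(x)\subset U\text{ and $\omega_Y(x)$ is not a singularity}\}.$$
This set differs from $\{x:\omega_Y(x)\subset U\}$ by a set of zero volume.

\subsection{Direction and speed}

Let $Z$ be the quotient of the set of non-zero vectors of $TM$ by the homothety $v\mapsto e\cdot v$. The map $[v]\mapsto(v/\|v\|,\log\|v\|)$ identifies $Z$ with the compact manifold $T^1M\times\RR/\ZZ$. We give it the maximum of the distances on the two factors, and denote by $\theta\colon Z\to M$ the projection.

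A vector field $Y$ induces the flow $\wh\varphi_t[v]=[D\varphi_t v]$ on $Z$. A regular point $x$ has the \emph{lift} $\wh x=[Y(x)]$, and lifting commutes with the flows. For $z=[v]$ let $\cN_z=v^\perp$, and define
$$A_t(z)=\frac{\|v\|}{\|D\varphi_tv\|}\;\Pi\circ D\varphi_t\colon\ \cN_z\to\cN_{\wh\varphi_t(z)},$$
where $\Pi$ is the orthogonal projection. Thus $A_t(\wh x)=\frac{\|Y(x)\|}{\|Y(\varphi_t x)\|}\Psi_t$ is the rescaled linear Poincar\'e flow. Both $\wh\varphi_t(z)$ and $A_t(z)$ are continuous in $(t,z,Y)$.

For the vector field $X$ we define the invariant set
$$\wh\Lambda=\{\wh x:x\in\Lambda\setminus\Sing(X)\}\ \cup\bigcup_{\sigma\in\Lambda\cap\Sing(X)}Z_\sigma,\qquad Z_\sigma=\{[v]:v\in E^*_\sigma\setminus\{0\}\}.$$
The next lemma adapts an argument of Li, Gan and Wen \cite{LGW}; see also \cite[Section 4.1]{CWYZ}. It is proved in the appendix.

\begin{Lemma}\label{l.limit}
The set $\wh\Lambda$ is compact. For any neighborhood $\wh U$ of $\wh\Lambda$ there are $U$ and $\cU$ such that, for $Y\in\cU$ and $x\in\cB(Y,U)$, one has $\wh\varphi^Y_t(\wh x)\in\wh U$ for all large $t$.
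\end{Lemma}

\subsection{Domination and weighted expansion}

Choose a smooth function $\chi\colon M\to[0,1]$ equal to $1$ near the singularities of type $+$ and to $0$ near all the other zeros of $X$. For $Y$ close to $X$, the \emph{weight}
$$w(x)=\|Y(x)\|^{2\chi(x)}$$
is positive and bounded from above on the regular set. For $v\in T_xM\setminus\{0\}$, put
$$b([v])=2\chi(x)\frac{\langle\nabla_vY,v\rangle}{\|v\|^2}+2\,{\rm d}\chi(Y(x))\log\|Y(x)\|,\qquad\beta_t=\int_0^tb\circ\wh\varphi_\tau\ud\tau.$$
The second term of $b$ is understood to vanish near the singularities, where ${\rm d}\chi=0$. Then $\beta_t(z)$ is continuous in $(t,z,Y)$, and at regular points
\begin{equation}\label{e.beta}
\beta_t(\wh x)=\log w(\varphi_t(x))-\log w(x).
\end{equation}

\begin{Proposition}\label{p.hyperbolic}
Over $\wh\Lambda$ there is a continuous $A_t$-invariant splitting $\cN=E\oplus F$ which extends $\cN^s\oplus\cN^u$. There is $T>0$ such that, on $\wh\Lambda$,
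\begin{equation}\label{e.hyperbolic}
\|A_T|_E\|\le\tfrac14\m(A_T|_F)\qquad\text{and}\qquad\log\m(A_T|_F)\ge3-\beta_T.
\end{equation}
\end{Proposition}
\begin{proof}
Domination is not affected by scalar factors and passes to closures. So (H1) gives a dominated splitting over the closure of the set of lifts of regular points of $\Lambda$.

For $z=[v]\in Z_\sigma$, identify $\cN_z$ with $T_\sigma M/\RR v$. In type $+$, let $F_z=E^*_\sigma/\RR v$ and let $E_z$ be the image of $E^{ss}_\sigma$. In type $-$, let $E_z=E^*_\sigma/\RR v$ and let $F_z$ be the image of $E^{uu}_\sigma$. On the strong space complementary to $E^*_\sigma$, the quotient map changes norms by a bounded factor. The map induced by $D\varphi_t$ on $E^*_\sigma/\RR v$ has norm at most $\|D\varphi_t|_{E^*_\sigma}\|$ and conorm at least $\m(D\varphi_t|_{E^*_\sigma})$. Since $\lambda^{ss}<\lambda^c<\lambda^{uu}$, this splitting is dominated.

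Thus $\wh\Lambda$ is a finite union of invariant compact sets having dominated splittings of dimensions $(s,u)$. By uniqueness these agree on the intersections. They define a continuous dominated splitting over $\wh\Lambda$.

It remains to prove that the cocycle $A'_t=e^{\beta_t}A_t|_F$ is uniformly expanding. We begin with $z=[v]\in Z_\sigma$.
\begin{itemize}
\item In type $+$, one has $e^{\beta_t}=\|D\varphi_tv\|^2/\|v\|^2$. For a unit vector $v'\in F_z$, the number $\|A'_tv'\|$ is then the factor by which $D\varphi_t$ multiplies area on the plane of $E^*_\sigma$ spanned by $v,v'$. It grows exponentially and uniformly, because $\lambda^c+\lambda^{uu}>0$.
\item In type $-$, one has $\beta_t=0$ and $\m(A'_t)\ge c\,\m(D\varphi_t|_{E^{uu}_\sigma})/\|D\varphi_t|_{E^*_\sigma}\|$ with $c>0$. This also grows exponentially.
\end{itemize}
Hence for some $\tau>0$ we have $\m(A'_\tau)>2$ on a neighborhood of $\bigcup Z_\sigma$ in $\wh\Lambda$.

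Now let $x\in\Lambda$ be regular. If its forward orbit eventually stays in $V$, then $\omega(x)\subset\Sing(X)$. The orbit of $\wh x$ then eventually stays in the above neighborhood, and $\m(A'_t(\wh x))\to\infty$. Otherwise $\varphi_t(x)\notin V$ for arbitrarily large $t$. On $\Lambda\setminus V$ the functions $\|X\|$ and $w$ are bounded away from $0$ and $\infty$, so $\m(A'_t(\wh x))\to\infty$ along these times by (H3) and \eqref{e.beta}.

Every point of $\wh\Lambda$ therefore has a time $t>0$ with $\m(A'_t)>2$. Compactness and the supermultiplicativity of $\m$ give uniform expansion. Any large $T$ satisfies \eqref{e.hyperbolic}.
\end{proof}

We fix this $T$ and write
$$f=\varphi_T,\qquad\wh f=\wh\varphi_T,\qquad\beta=\beta_T,\qquad x_k=f^k(x).$$
We extend $E,F$ to continuous complementary subbundles of $\cN$ near $\wh\Lambda$, and write $E_x,F_x$ for $E_{\wh x},F_{\wh x}$. We also extend $\log|\det A_T|_F|$ from $\wh\Lambda$ to a continuous function $J$ on $Z$.

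\subsection{The entropy formula on the compactification}

\begin{Lemma}\label{l.zero}
Any $\wh f$-invariant measure on $Z_\sigma$ has zero entropy.
\end{Lemma}
\begin{proof}
For $\rho>0$, let $H_\rho\subset T_\sigma M$ be spanned by the real and imaginary parts of the complex eigenvectors of $Df(\sigma)$ whose eigenvalue has modulus $\rho$. By the Jordan form, for any $v\ne0$ the direction of $Df^n(\sigma)v$ approaches some $H_\rho$. So the measure is carried by finitely many invariant compact sets $\{[v]:v\in H_\rho\setminus\{0\}\}$. For a suitable Euclidean norm on $H_\rho$, the map $Df(\sigma)$ is a similarity. It preserves the Riemannian metric $|{\rm d}v|/|v|$, which passes to the quotient. Hence $\wh f$ is an isometry on each of these sets.
\end{proof}

The hypothesis on $\beta$ below will come from the fact that the speed is bounded from above. This fact is put to a similar use in \cite[Section 5.2]{CWYZ}, for singularities of index $d-1$.

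\begin{Proposition}\label{p.entropy}
Let $\wh\mu$ be an $\wh f$-invariant probability measure on $\wh\Lambda$ with $\int\beta\ud\wh\mu\le0$. Then $h_{\wh\mu}(\wh f)\le\int J\ud\wh\mu$. If equality holds, $\theta_*\wh\mu$ is regular and satisfies the entropy formula.
\end{Proposition}
\begin{proof}
Write $\wh\mu=(1-q)\wh\mu_0+q\wh\mu_1$, where $\wh\mu_1$ is carried by $\bigcup Z_\sigma$ and $\wh\mu_0$ is the lift of a regular measure $\mu_0$. A term with coefficient zero is omitted.

Lifting is an isomorphism from $\mu_0$ to $\wh\mu_0$. The function $J(\wh x)-\log|\det\Psi_T|_{\cN^u_x}|$ is a bounded coboundary. So \eqref{e.coboundary} and \eqref{e.ruelle} give $h_{\wh\mu_0}(\wh f)\le\int J\ud\wh\mu_0$, with equality exactly when $\mu_0$ satisfies the entropy formula.

By \eqref{e.coboundary} and \eqref{e.beta} we have $\int\beta\ud\wh\mu_0=0$, hence $q\int\beta\ud\wh\mu_1\le0$. Since $J\ge u(3-\beta)$ on $\wh\Lambda$ by \eqref{e.hyperbolic}, we get $q\int J\ud\wh\mu_1\ge3uq$. With Lemma~\ref{l.zero},
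$$\int J\ud\wh\mu-h_{\wh\mu}(\wh f)\ge(1-q)\Big(\int J\ud\wh\mu_0-h_{\wh\mu_0}(\wh f)\Big)+3uq.$$
Both terms on the right are non-negative, and the proposition follows.
\end{proof}

\section{Empirical measures near multi-singular hyperbolic sets}

This section contains the proof of Theorem~\ref{t.C}. For a regular point $x$ of $Y$ we consider the \emph{rescaled Bowen balls}
$$B_n(x,r)=\{y:\ d(y_k,x_k)\le r\|Y(x_k)\|\text{ for }0\le k\le n\}$$
and the measures $e_n(x)=\frac1n\sum_{k=0}^{n-1}\delta_{\wh f^k(\wh x)}$. Let $\wh\cM_x(Y)$ be the set of accumulation points of $(e_n(x))$.

\subsection{Rescaled flow boxes and graph transforms}\label{ss.graph}

For $(t,\xi)\in\RR\times\cN_x$ put $c_x(t,\xi)=\varphi_t(\exp_x(\|Y(x)\|\xi))$. Estimates of the following kind are classical, see \cite{GY,WW}.

\begin{Lemma}\label{l.charts}
Given $\kappa>0$, there are $\cU$, radii $r_0>r_1>0$ and $C_0\geq1$ such that, for any $Y\in\cU$ and any regular point $x$:
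\begin{enumerate}
\item On the ball of radius $r_0$, the map $c_x$ is a $C^1$ embedding which multiplies distances by a factor between $\frac12\|Y(x)\|$ and $2\|Y(x)\|$. Its image contains the ball of radius $\frac{r_0}2\|Y(x)\|$ at $x$.
\item On the ball of radius $r_1$, the map $c_{f(x)}^{-1}\circ f\circ c_x$ is defined and has the form
$$(t,\xi)\mapsto(t+\tau_x(\xi),P_x(\xi)),\qquad|\tau_x(\xi)|\le C_0|\xi|.$$
Here $P_x\colon\cN_x\to\cN_{f(x)}$ is a globally defined $C^1$ map, with $P_x(0)=0$ and $\|DP_x-A_T(\wh x)\|\le\kappa$ everywhere.
\item If $Y=X$ is $C^{1+\alpha}$, then $DP_x$ is $\alpha$-H\"older with a constant independent of $x$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In the chart $v\mapsto\exp_x(\|Y(x)\|v)$, the vector field becomes
$$Y_x(v)=\|Y(x)\|^{-1}(\exp_x^*Y)(\|Y(x)\|v).$$
It has norm $1$ at the origin, and its derivative is uniformly bounded on a ball of fixed radius. The flow box map $(t,\xi)\mapsto\varphi_t^{Y_x}(\xi)$ thus has a derivative within $O(|t|+|\xi|)$ of the isometry $(t,\xi)\mapsto tY_x(0)+\xi$, uniformly in $x$ and $Y$. This gives item 1.

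In these charts at $x$ and $f(x)$, the derivative of $f$ at $v$ is
$$\frac{\|Y(x)\|}{\|Y(f(x))\|}\,D(\exp_{f(x)}^{-1}\circ f\circ\exp_x)(\|Y(x)\|v).$$
Both factors are uniformly bounded. The second has arbitrarily small oscillation when $|v|$ is small and $Y$ is close to $X$. Therefore $c_{f(x)}^{-1}\circ f\circ c_x$ is defined on a ball of uniform radius, and its derivative is bounded and has small oscillation near $0$. It fixes $0$ and commutes with translations in $t$. So it has the stated form, with a local map $P^0_x$ such that $DP^0_x(0)=A:=A_T(\wh x)$.

Take a fixed bump function $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $P_x=A+\zeta(|\cdot|/r_1)(P_x^0-A)$. Then $\|DP_x-A\|$ is at most a fixed multiple of the oscillation of $DP^0_x$ on $\cN_x(2r_1)$. This gives item 2 for $r_1$ and $\cU$ small. If $X$ is $C^{1+\alpha}$, all the maps above are uniformly $C^{1+\alpha}$, which gives item 3.
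\end{proof}

Let $G\colon\cN_z\to\cN_{z'}$ and $L\colon F_z\to E_z$ be linear, and let $\pi_E,\pi_F$ be the projections of the splitting. Set
$$Q(G,L)=\pi_F\circ G\circ({\rm Id}+L),\qquad S(G,L)=\pi_E\circ G\circ({\rm Id}+L)\circ Q(G,L)^{-1}.$$
Thus $G$ maps the graph of $L$ onto the graph of $S(G,L)$.

\begin{Lemma}\label{l.linear}
Given $\gamma>0$, there are $\kappa>0$, $\cU$ and an open neighborhood $\wh U\subset\theta^{-1}(U_0)$ of $\wh\Lambda$ with the following properties. If $Y\in\cU$, if $z$ and $z'=\wh f_Y(z)$ belong to $\wh U$, and if $\|G-A^Y_T(z)\|\le\kappa$ and $\|L\|\le1$, then:
\begin{enumerate}
\item $\log\m(Q(G,L))\ge2-\beta^Y(z)$ and $\log|\det Q(G,L)|\ge J(z)-\gamma$;
\item $S(G,\cdot)$ is a $\frac12$-Lipschitz map of the unit ball into itself;
\item $S$ and $\log|\det Q|$ are uniformly Lipschitz functions of $(G,L)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $Y=X$, $z\in\wh\Lambda$ and $G=A_T(z)$, we have $Q(G,L)=A_T|_F$ and $S(G,L)=A_T|_E\circ L\circ(A_T|_F)^{-1}$. By \eqref{e.hyperbolic}, the inequalities of item 1 are then strict, and $S(G,\cdot)$ is linear of norm at most $\frac14$. The maps $Q$ and $S$ are smooth in $(G,L)$ where $Q$ is invertible. The lemma follows by continuity and compactness.
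\end{proof}

Given $\gamma$, we apply Lemma~\ref{l.linear} and then Lemma~\ref{l.charts}. We increase $C_0$ so that $\|\pi_F\|\le C_0$ on $\wh U$. We call $\wh U,\cU,r_1,C_0,(P_x)$ the \emph{data associated with $\gamma$}. A regular point $x$ is \emph{confined} if $\wh f^k(\wh x)\in\wh U$ for all $k\ge0$. A $C^1$ map $\psi\colon F_x\to E_x$ is \emph{admissible} if $\|D\psi\|\le1$.

Let $x$ be confined and let $\psi_0$ be admissible. The derivative of $a\mapsto\pi_FP_x(a+\psi_0(a))$ is $Q(DP_x,D\psi_0)$, whose inverse is uniformly bounded. By Hadamard's theorem this map is a diffeomorphism $F_x\to F_{x_1}$. So $P_x$ sends the graph of $\psi_0$ onto the graph of an admissible map. By induction we obtain admissible maps $\psi_k$ and diffeomorphisms $g_k\colon F_x\to F_{x_k}$, with $g_0={\rm Id}$, such that the points
$$\xi_k=g_k(a)+\psi_k(g_k(a))\qquad\text{satisfy}\qquad\xi_{k+1}=P_{x_k}(\xi_k).$$
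Writing $L_k=D\psi_k(g_k(a))$, we have
\begin{equation}\label{e.chain}
L_{k+1}=S(DP_{x_k}(\xi_k),L_k),\qquad Dg_{k+1}(a)=Q(DP_{x_k}(\xi_k),L_k)\,Dg_k(a).
\end{equation}

\subsection{Volume and number of rescaled Bowen balls}

\begin{Lemma}\label{l.volume}
For the data associated with $\gamma$, there is $C>0$ such that for any $Y\in\cU$, any confined point $x$ and any $n\ge1$,
$$\Leb(B_n(x,r_1/2))\le C\exp\Big(n\gamma-n\int J\ud e_n(x)\Big).$$
\end{Lemma}
\begin{proof}
For $y$ in this ball, the coordinates $(t_k,\xi_k)=c_{x_k}^{-1}(y_k)$ have norm at most $r_1$. Hence $\xi_{k+1}=P_{x_k}(\xi_k)$ for $k<n$. Foliate $\cN_x$ by the graphs of the constant maps $\psi_0$. On each leaf, the possible values of $\xi_0$ correspond to parameters in $g_n^{-1}(F_{x_n}(C_0r_1))$. By \eqref{e.chain} and Lemma~\ref{l.linear},
$$\log|\det Dg_n|\ge n\int J\ud e_n(x)-n\gamma$$
everywhere. Since $|(t_0,\xi_0)|\le r_1$ and $c_x$ has bounded Jacobian, Fubini's theorem gives the bound.
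\end{proof}

The next lemma is the reason for recording the speed in $Z$.

\begin{Lemma}\label{l.count}
Let $\wh\mu$ be an $\wh f_X$-invariant probability measure with finite entropy $h$, and let $r,\gamma>0$. There are $\cU$ and an open neighborhood $\wh\cO$ of $\wh\mu$ with the following property. For any $Y\in\cU$ and any compact set $K$ of regular points of $Y$, there is $C>0$ such that, for all $n\geq1$, any set
$$R\subset\{x\in K:\ x_0,\dots,x_n\in U_0\text{ and }e_n(x)\in\wh\cO\}$$
is covered by at most $Ce^{n(h+\gamma)}$ balls $B_n(x,r)$ with $x\in R$.
\end{Lemma}
\begin{proof}
\begin{Claim}
There is $\e\in(0,\frac12)$ with the following property, for $Y$ close to $X$. Let $x,y$ be regular points whose iterates up to time $n$ lie in $U_0$. Assume that $\big|\log\|Y(y)\|-\log\|Y(x)\|\big|\le\frac12$ and that $d(\wh\varphi_t(\wh x),\wh\varphi_t(\wh y))\le\e$ for all $t\in[0,nT]$. Then $y\in B_n(x,r)$.
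\end{Claim}
\begin{proof}
The continuous function $t\mapsto\log\|Y(\varphi_ty)\|-\log\|Y(\varphi_tx)\|$ starts in $[-\frac12,\frac12]$ and stays within $\e$ of $\ZZ$. So it stays in $[-\e,\e]$.

Near each singularity $\sigma\in\Lambda$, fix a convex chart in which $DY$ is close to the invertible matrix $DX(\sigma)$. Suppose that $x_k,y_k$ lie in such a chart. Their velocities have close directions, and norms in a ratio close to $1$. Thus, in coordinates and with uniform constants,
$$d(x_k,y_k)\le C'|Y(x_k)-Y(y_k)|\le C''\e\|Y(x_k)\|.$$
In the remaining case $\|Y(x_k)\|$ is bounded away from zero, while $d(x_k,y_k)=O(\e)$. So any small $\e$ works.
\end{proof}

Take a finite partition $\cQ_0$ of $Z$ whose atoms have boundaries of zero $\wh\mu$-measure. We choose it so fine that two points of one atom stay $\e/2$-close under $\wh\varphi_t^X$ for $t\in[0,T]$. Choose $m$ such that $\cQ=\bigvee_{i=0}^{m-1}\wh f_X^{-i}\cQ_0$ has entropy $H_{\wh\mu}(\cQ)<m(h+\gamma)$. For $Y$ close to $X$, two points of one atom of $\cQ$ stay $\e$-close under $\wh\varphi_t^Y$ for $t\in[0,mT]$.

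Choose a positive probability vector $(p_W)_{W\in\cQ}$ with $-\sum\wh\mu(W)\log p_W<m(h+\gamma)$. As the boundaries have zero measure, there is a continuous function $\Phi$ with $\Phi\ge-\log p_W$ on each atom $W$ and $\int\Phi\ud\wh\mu<m(h+\gamma)$. Let
$$\wh\cO=\Big\{\wh\nu:\int\Phi\ud\wh\nu<m(h+\gamma)\Big\}.$$
For $x\in R$ there is a residue $j$ modulo $m$ such that
$$\sum_{k\in I_j}\Phi(\wh f^k_Y(\wh x))<n(h+\gamma),\qquad\text{where }I_j=\{0\le k<n:k\equiv j\bmod m\}.$$
We label $x$ by $j$, by the integer part of $2\log\|Y(x)\|$, by the atom of $\wh x$, and by the word $(W_k)_{k\in I_j}$ of the atoms containing the points $\wh f_Y^k(\wh x)$.

The first three entries take a bounded number of values, since $K$ is compact. For fixed $j$, each word that occurs satisfies $\prod p_{W_k}>e^{-n(h+\gamma)}$, and the sum of these products over all words is $1$. So there are at most $Ce^{n(h+\gamma)}$ labels. The intervals $[0,m]$ and $[k,k+m]$, $k\in I_j$, cover $[0,n]$. Hence the claim applies to any two points of $R$ with the same label.
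\end{proof}

\subsection{Limit measures are SRB: proof of Theorem~\ref{t.C}}

Call a probability measure $\wh\mu$ on $Z$ \emph{negligible} if there are $U$, $\cU$ and an open neighborhood $\wh\cO$ of $\wh\mu$ such that
$$\Leb\{x\in\cB(Y,U):\ \wh\cM_x(Y)\cap\wh\cO\ne\emptyset\}=0\qquad\text{for all }Y\in\cU.$$
The other probability measures form a compact set $\cP$, possibly empty. It is a robust version of the set of SRB-like measures of \cite{CE}.

\begin{Proposition}\label{p.main}
The set $\cP$ has the following properties.
\begin{enumerate}
\item For any open set $\wh\cO\supset\cP$ there are $U$ and $\cU$ such that $\wh\cM_x(Y)\subset\wh\cO$ for every $Y\in\cU$ and almost every $x\in\cB(Y,U)$.
\item For any $\wh\mu\in\cP$, the projection $\theta_*\wh\mu$ is a regular $f$-invariant measure on $\Lambda$ which satisfies the entropy formula.
\end{enumerate}
\end{Proposition}
\begin{proof}
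The complement of $\wh\cO$ is a compact set of negligible measures. A finite covering gives item 1.

Let $\wh\mu\in\cP$. By definition and by Lemma~\ref{l.limit}, it is the limit of measures $\wh\nu_j\in\wh\cM_{p_j}(Y_j)$, where $Y_j\to X$ and the supports of the $\wh\nu_j$ lie in smaller and smaller neighborhoods of $\wh\Lambda$. Each $\wh\nu_j$ is $\wh f_{Y_j}$-invariant. For any $Y$ close to $X$, \eqref{e.beta} gives
$$\int\beta^Y\ud e_n(x)=\tfrac1n\big(\log w(x_n)-\log w(x)\big).$$
Since $w$ is bounded from above, $\int\beta^{Y_j}\ud\wh\nu_j\le0$. In the limit, $\wh\mu$ satisfies the assumptions of Proposition~\ref{p.entropy}. Writing $h=h_{\wh\mu}(\wh f)$, it remains to exclude that
$$4\gamma:=\int J\ud\wh\mu-h>0.$$

Assume this, and take the data associated with $\gamma$. Apply Lemma~\ref{l.count} with $r=r_1/2$, and reduce $\wh\cO$ so that $\int J\ud\wh\nu>\int J\ud\wh\mu-\gamma$ on $\wh\cO$. Let $Y$ be close to $X$ and let $K$ be a compact set of regular points. By Lemmas~\ref{l.volume} and~\ref{l.count}, the confined points $x\in K$ with $e_n(x)\in\wh\cO$ form a set of volume at most
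$$C\exp\Big(n(h+\gamma)+2n\gamma-n\int J\ud\wh\mu\Big)=Ce^{-n\gamma}.$$
Apply the Borel--Cantelli lemma and let $K$ exhaust the regular set. We find that almost no confined point has a limit measure in $\wh\cO$.

By Lemma~\ref{l.limit}, for $U$ and $\cU$ small every point of $\cB(Y,U)$ has a confined iterate. This iterate has the same limit measures. Hence $\wh\mu$ is negligible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
If $\Lambda$ is a critical element which is not a sink, its basin has zero volume. So let $\Lambda$ be of saddle type. Apply item 1 of Proposition~\ref{p.main} to the $\frac1j$-neighborhoods of $\cP$. It gives $\wh\cM_x(X)\subset\cP$ for almost every $x\in\Basin(\Lambda)$. For any $Y$ and any regular $x$, each measure of $\cM_x(Y)$ has the form
$${\rm av}(Y,\wh\nu)=\frac1T\int_0^T(\varphi_t^Y)_*\theta_*\wh\nu\ud t,\qquad\wh\nu\in\wh\cM_x(Y).$$
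By item 2 and Section~\ref{ss.exponents}, ${\rm av}(X,\wh\nu)$ is an SRB measure on $\Lambda$ whenever $\wh\nu\in\cP$.
\end{proof}

\begin{Corollary}\label{c.robust}
Let $\cO$ be an open set of probability measures on $M$ containing all the SRB measures of $X$ on $\Lambda$. There are $U$ and $\cU$ such that $\cM_x(Y)\subset\cO$ for every $Y\in\cU$ and almost every $x$ with $\omega_Y(x)\subset U$.
\end{Corollary}
\begin{proof}
The continuous map ${\rm av}$ sends the compact set $\{X\}\times\cP$ into $\cO$. So it sends a product neighborhood of this set into $\cO$. Now apply item 1 of Proposition~\ref{p.main}.
\end{proof}

\section{Physical measures for $C^{1+\alpha}$ multi-singular hyperbolic flows}

We first establish a local statement, from which Theorems~\ref{t.A} and~\ref{t.B} are deduced at the end of the section. The set $\Lambda$ need not be attracting, isolated or chain transitive.

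\begin{Theorem}\label{t.local}
Let $X$ be $C^{1+\alpha}$ and let $\Lambda$ be a multi-singular hyperbolic set of saddle type. Then:
\begin{enumerate}
\item $\Lambda$ carries finitely many ergodic SRB measures $\nu_1,\dots,\nu_k$, $k\geq0$, and they are physical;
\item there is a neighborhood $U$ of $\Lambda$ such that almost every $x$ with $\omega(x)\subset U$ belongs to $\bigcup_i\Basin(\nu_i)$;
\item $\Leb(\Basin(\Lambda))>0$ if and only if $k\ge1$.
\end{enumerate}
\end{Theorem}

For the proof we take $Y=X$ and the data associated with $\gamma=1$. We fix $r>0$ such that $6r\le r_1$, $6C_0r\le1$ and $3r\operatorname{Lip}(\|X\|)\le1$. The last condition and the triangle inequality give
\begin{equation}\label{e.triangle}
B_n(x,r)\cap B_n(x',r)\ne\emptyset\quad\Longrightarrow\quad x'\in B_n(x,3r).
\end{equation}
We also set
$$\delta=\frac r{8(C_0+1)},\qquad\varrho=\frac1{1+\max|\beta|}.$$

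\subsection{Hyperbolic times}

An integer $n\ge1$ is a \emph{hyperbolic time} of a regular point $x$ if
$$w(x_n)\le e^{n-k}w(x_k)\qquad\text{for all }0\le k\le n.$$

\begin{Lemma}\label{l.times}
The hyperbolic times of any regular point have lower density at least $\varrho$.
\end{Lemma}
\begin{proof}
This is Pliss's argument. The hyperbolic times are those at which $s_k=k-\log w(x_k)$ equals its running maximum. The running maximum increases only at these times, and by at most $1/\varrho$ because of \eqref{e.beta}. On the other hand $s_n\ge n-\log\sup w$.
\end{proof}

\begin{Lemma}\label{l.distortion}
There is $C_1>1$ with the following property. Let $n$ be a hyperbolic time of a confined point $x$, and let $\psi_0$ be admissible with $\psi_0(0)=0$. In the notation of Section~\ref{ss.graph}, if $|g_n(a)|\le1$ then
$$|g_k(a)|\le e^{k-n}|g_n(a)|\quad(0\le k\le n),\qquad C_1^{-1}\le\frac{|\det Dg_n(a)|}{|\det Dg_n(0)|}\le C_1.$$
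\end{Lemma}
\begin{proof}
All the $\psi_k$ and $g_k$ vanish at $0$. By \eqref{e.chain}, Lemma~\ref{l.linear} and \eqref{e.beta}, the map $g_k\circ g_n^{-1}$ is Lipschitz with constant
$$e^{-2(n-k)}w(x_n)/w(x_k)\le e^{k-n}.$$
This gives the first estimate, and $|\xi_k|\le2e^{k-n}$.

Let $\e_k=\|L_k-D\psi_k(0)\|$. Then $\e_0\le2$, and $\e_{k+1}\le\frac12\e_k+C|\xi_k|^\alpha$ by \eqref{e.chain} and Lemmas~\ref{l.charts} and~\ref{l.linear}. So $\sum_{k<n}(\e_k+|\xi_k|^\alpha)$ is uniformly bounded. By the same lemmas, a fixed multiple of this sum bounds $\big|\log|\det Dg_n(a)|-\log|\det Dg_n(0)|\big|$.
\end{proof}

\subsection{Admissible graphs and basins of SRB measures}

\begin{Definition}
Let $\nu$ be an ergodic SRB measure on $\Lambda$. An open set $O$ of regular points with lifts in $\wh U$ is a \emph{trap} for $\nu$ if there is $c>0$ such that, for every $y\in O$ and every admissible $\psi\colon F_y\to E_y$ with $\psi(0)=0$,
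$$\Leb_{F_y}\big\{a\in F_y(\delta):\ c_y(0,a+\psi(a))\in\Basin(\nu)\big\}\ge c.$$
\end{Definition}

\begin{Lemma}\label{l.trap}
Let $\nu$ be an ergodic SRB measure on $\Lambda$. The orbit of $\nu$-almost every point is contained in the union of the traps for $\nu$. Moreover $\Leb(\Basin(\nu)\cap\Basin(\Lambda))>0$.
\end{Lemma}
\begin{proof}
By item 3 of Theorem~\ref{t.pesin}, $\nu$-almost every $z_0$ lies in a block $\Gamma_\ell$ such that
$$W=W^u_{loc}(z_0)\cap\Gamma_\ell\cap\Lambda\cap\Basin(\nu)$$
has positive volume in every neighborhood of $z_0$ in $W^u_{loc}(z_0)$. Let $z=\varphi_{t_0}(z_0)$, and let $I$ be a short open interval around $t_0$. Flowing a small neighborhood of $z_0$ in $W^u_{loc}(z_0)$ during $I$, we get a $(u+1)$-dimensional disc $\Sigma_0$ through $z$, transverse to $E^s(z)$. The set $W'=\Sigma_0\cap\varphi_I(W)$ has positive volume in every neighborhood of $z$ in $\Sigma_0$. It is contained in $\Lambda\cap\Basin(\nu)$ and, together with $z$, in a single block.

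In the chart $c_z$, the space $E^s(z)$ is the graph of a linear map from $E_z=\cN^s_z$ to the time axis. By item 1 of Theorem~\ref{t.pesin}, for $\delta'\in(0,\delta)$ small the following holds whenever $y\in M$ and $p\in W'$ are close enough to $z$. In the chart $c_y$, the manifold $W^s_{loc}(p)$ contains a graph
$$\{(t_p(v),\,a_p(v)+v):v\in E_y(\delta')\},$$
where $a_p$ takes values in $F_y$ and is $\frac12$-Lipschitz, and $t_p$ is uniformly Lipschitz. Moreover $t_p(0)$ and $a_p(0)$ tend to $0$ as $y,p\to z$.

Let $\psi$ be admissible with $\psi(0)=0$, and consider the disc
$$\Sigma=\{c_y(t,a+\psi(a)):|t|<\delta',\ |a|<\delta'\}.$$
For $y,p$ in a small neighborhood $O$ of $z$, independent of $\psi$, the map $\psi\circ a_p$ is a contraction of $E_y(\delta')$. Its fixed point has norm at most $2|a_p(0)|$. So $W^s_{loc}(p)$ meets $\Sigma$ near $z$, with an angle bounded away from zero.

By item 2 of Theorem~\ref{t.pesin}, the holonomy image of $W'\cap O$ in $\Sigma$ has volume bounded below, independently of $y$ and $\psi$. This image lies in $\Basin(\nu)$, which is invariant under the flow. By Fubini's theorem in the coordinates $(t,a)$, the set $O$ is a trap.

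Finally, foliate a neighborhood of $z$ by discs parallel to $\Sigma_0$. Those close to $\Sigma_0$ meet $\bigcup_{p\in W'}W^s_{loc}(p)$ in sets of positive volume. So this union has positive volume in $M$, and it is contained in $\Basin(\nu)\cap\Basin(\Lambda)$.
\end{proof}

\begin{Proposition}\label{p.capture}
Let $O$ be a finite union of traps, for measures $\nu_1,\dots,\nu_k$. Then almost every confined point $x$ such that
\begin{equation}\label{e.frequency}
\liminf_{N\to\infty}\tfrac1N\#\{0\leq n<N:x_n\in O\}\ge1-\varrho/2
\end{equation}
belongs to $\bigcup_i\Basin(\nu_i)$.
\end{Proposition}
\begin{proof}
Let $B=\bigcup_i\Basin(\nu_i)$. Assume that the confined points outside $B$ which satisfy \eqref{e.frequency} form a set $R$ of positive volume. Let $p\in R$ be a density point. For $\e$ small, a neighborhood of $p$ has a $C^1$ foliation by the open discs
$$\{c_p(t,v+a):a\in F_p,\ |a|<\e\},\qquad(t,v)\in\RR\times E_p,\quad|(t,v)|<\e.$$
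By Fubini's theorem one of them, $D$, contains a compact set $K\subset R$ with $\Leb_D(K)>0$.

For $x\in D$ the change of charts $c_x^{-1}\circ c_p$ is $C^1$ close to the identity near $0$, and $E_x,F_x$ are close to $E_p,F_p$. So in the chart $c_x$ the disc $D$, and even the concentric disc ten times larger, is a graph with small derivative over a domain of $F_x$. Using a cut-off, we can write for each $x\in K$
$$D=\{c_x(t(a),a+\psi_0(a)):a\in\Omega_x\},\qquad t(0)=0,\quad\psi_0(0)=0,$$
with $\psi_0$ admissible. These parametrizations are uniformly bi-Lipschitz, and the functions $t$ are uniformly Lipschitz. Since $K$ is compact, the domains $\Omega_x\subset F_x$ contain a ball of uniform radius at $0$.

Let $K_n$ be the set of $x\in K$ such that $n$ is a hyperbolic time and $x_n\in O$. By Lemma~\ref{l.times} and \eqref{e.frequency}, each point of $K$ belongs to $K_n$ for a set of $n$ of lower density at least $\varrho/2$. By Fatou's lemma,
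\begin{equation}\label{e.Kn}
\limsup_{n\to\infty}\Leb_D(K_n)>0.
\end{equation}

\begin{Claim}
There is $C>1$ such that, for $n$ large and $x\in K_n$, the set $B_n(x,3r)\cap D$ has diameter at most $Ce^{-n}$ and
$$\Leb_D(B_n(x,3r))\le C\Leb_D(B_n(x,r)\cap B).$$
\end{Claim}
\begin{proof}
We iterate the graph of $\psi_0$ along the orbit of $x$, and put $\Delta=|\det Dg_n(0)|$. Let $y\in B_n(x,3r)\cap D$ have parameter $a$. The coordinates $c_{x_j}^{-1}(y_j)$ have norm at most $6r\le r_1$, so their normal components are the points $\xi_j$ of Section~\ref{ss.graph}. Hence $|g_n(a)|\le6C_0r\le1$. Lemma~\ref{l.distortion} gives $|a|\le e^{-n}$ and
$$\Leb_D(B_n(x,3r))\le C'/\Delta.$$

Conversely, let $a\in g_n^{-1}(F_{x_n}(\delta))$. Then $|a|\le\delta e^{-n}$. For $n$ large, $a$ is thus the parameter of a point $y\in D$, and $|t(a)|\le r/4$. Moreover $|\xi_j|\le2\delta e^{j-n}$, so that $\sum_{j<n}|\xi_j|\le2\delta$. Define $t_0=t(a)$ and $t_{j+1}=t_j+\tau_{x_j}(\xi_j)$. Then
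$$|t_j|+|\xi_j|\le r/4+2C_0\delta+2\delta=r/2\qquad(0\le j\le n).$$
By Lemma~\ref{l.charts} and induction, $y_j=c_{x_j}(t_j,\xi_j)$ for $0\le j\le n$. Hence $y\in B_n(x,r)$, and $y$ is on the orbit of $c_{x_n}(0,\xi_n)$.

Since $x_n$ lies in one of finitely many traps, the point $c_{x_n}(0,\xi_n)$ belongs to $B$ for a set of values $g_n(a)\in F_{x_n}(\delta)$ whose volume is uniformly bounded below. By Lemma~\ref{l.distortion}, we get $\Leb_D(B_n(x,r)\cap B)\ge c'/\Delta$. The constants $C',c'>0$ do not depend on $n$ or $x$.
\end{proof}

For $n$ large, choose a maximal family of pairwise disjoint balls $B_n(x^i,r)$ with $x^i\in K_n$. It is finite, because for fixed $n$ these sets contain ordinary balls of uniform radius. By \eqref{e.triangle}, the balls $B_n(x^i,3r)$ cover $K_n$. Since $B\cap K=\emptyset$, the claim gives
$$\Leb_D(K_n)\le C\sum_i\Leb_D(B_n(x^i,r)\cap B)\le C\Leb_D\{y\in D\setminus K:d(y,K)\le Ce^{-n}\}.$$
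The last term tends to $0$, as $K$ is compact. This contradicts \eqref{e.Kn}.
\end{proof}

\subsection{Finiteness: proof of Theorem~\ref{t.local}}

Let $O_\infty$ be the union of all the traps, for all the ergodic SRB measures on $\Lambda$. Take $\wh\mu\in\cP$ and let $\mu=\theta_*\wh\mu$. By Proposition~\ref{p.main}, the average $\bar\mu$ is an SRB measure on $\Lambda$. By Lemma~\ref{l.trap}, the set of points whose whole orbit lies in $O_\infty$ has full $\bar\mu$-measure. This set is invariant under the flow, so $\mu(O_\infty)=1$.

Hence some finite union of traps $O$ satisfies
$$\wh\mu(\theta^{-1}(O))>1-\varrho/2.$$
This is an open condition on $\wh\mu$, and $\cP$ is compact. So one finite union of traps $O$ works for every $\wh\mu\in\cP$. Let $\nu_1,\dots,\nu_k$ be the corresponding measures. If $\cP$ is empty, we take $O=\emptyset$ and $k=0$.

By item 1 of Proposition~\ref{p.main}, there is $U$ such that for almost every $x\in\cB(X,U)$, all the measures of $\wh\cM_x(X)$ satisfy the same inequality. As $O$ is open, such a point and its iterates satisfy \eqref{e.frequency}. After reducing $U$, one of these iterates is confined, by Lemma~\ref{l.limit}. Proposition~\ref{p.capture} now gives item 2.

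By Lemma~\ref{l.trap}, any ergodic SRB measure $\nu$ on $\Lambda$ satisfies $\Leb(\Basin(\nu)\cap\Basin(\Lambda))>0$. So it is physical. Since distinct measures have disjoint basins, item 2 shows that it is one of the $\nu_i$. Items 1 and 3 follow. \qed

\subsection{Proofs of Theorems~\ref{t.A} and~\ref{t.B}}

Suppose that a chain recurrence class $C$ is a hyperbolic critical element. We then take for $U_C$ a small isolating neighborhood. For $Y$ close to $X$, a point with $\omega_Y(x)\subset U_C$ lies on the stable manifold of the continuation of $C$. If $C$ is not a sink, these points form a set of zero volume. If $C$ is a sink, they lie in the basin of the invariant measure of its continuation, and this measure depends continuously on $Y$.

\begin{proof}[Proof of Theorem~\ref{t.A}]
For the other classes $C$, let $U_C$ be given by Theorem~\ref{t.local}. By Lemma~\ref{l.cover}, there are finitely many $U_C$ such that each $\omega$-limit set lies in one of them. So almost every point belongs to the basin of one of finitely many physical measures $\mu_1,\dots,\mu_k$. Each of them is an ergodic SRB measure or the measure of a sink. Since their basins have full volume, there is no other physical measure.

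Conversely, the measure of a sink is physical. An ergodic SRB measure is carried by a class which is not a critical element, so it is physical by Theorem~\ref{t.local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
We may assume that $\cO$ is open. By Theorem~\ref{t.A} and the ergodic decomposition, it contains all the SRB measures of $X$ and the measures of its sinks. For each class $C$ which is not a critical element, let $U_C$ be given by Corollary~\ref{c.robust}. Then, for every class $C$ and for $Y$ in a neighborhood $\cU_C$ of $X$, almost every $x$ with $\omega_Y(x)\subset U_C$ satisfies $\cM_x(Y)\subset\cO$. By Lemma~\ref{l.cover}, only finitely many classes are needed.
\end{proof}

An \emph{attractor} is a transitive set which is the maximal invariant set in a trapping neighborhood. The next corollary is the only statement of this paper that depends on the generic results of \cite{CWYZ}.

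\begin{Corollary}\label{c.open}
Every vector field in a $C^1$ open and dense subset of $\cX^*(M)$ has finitely many attractors whose basins together have full volume.
\end{Corollary}
\begin{proof}
By \cite[Theorems 6.1 and 6.5]{CWYZ}, each $X$ in an open and dense set $\cU_0\subset\cX^*(M)$ has finitely many attractors, all robustly transitive; if $X$ is $C^\infty$, they carry its physical measures. Fix a $C^\infty$ vector field $X\in\cU_0$. Choose open trapping neighborhoods $W_i$ of its attractors, whose maximal invariant sets remain attractors for $Y$ close to $X$.

Apply Theorem~\ref{t.B} to $\cO=\{\mu:\mu(\bigcup W_i)>0\}$. For $Y$ in an open neighborhood of $X$, almost every orbit enters some $W_i$. The union of these neighborhoods over all such $X$ is open and dense.
\end{proof}

\begin{Remark}\rm
Theorem~\ref{t.A} fails for general star vector fields. Consider Bowen's example on the sphere: an attracting heteroclinic cycle between two saddles with negative divergence, the rest of the chain recurrent set consisting of hyperbolic singularities. A periodic orbit of a $C^1$ close vector field spends most of its time near the two saddles, so it is a hyperbolic sink. The example is therefore a star vector field. Yet its time averages diverge on an open set \cite{T}.
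\end{Remark}

\appendix
\section{Limit directions at the singularities}

Here we prove Lemma~\ref{l.limit}. Let $\sigma$ have type $+$, and fix $\rho$ with $\lambda^{ss}<\rho<\min(\lambda^c,0)$. In a chart with an adapted norm, take a narrow closed cone $C_\sigma$ around $E^{ss}_\sigma$ and a small closed ball $V_\sigma$ around $\sigma$. They can be chosen so that, for $Y$ close to $X$ and along orbit arcs contained in $V_\sigma$:
\begin{itemize}
\item the cone is invariant under the backward tangent flow;
\item $\frac{\rm d}{{\rm d}t}\log\|D\varphi_tv\|\le\rho$ as long as $D\varphi_tv\in C_\sigma$.
\end{itemize}
For type $-$ we do the same with $E^{uu}_\sigma$, reversing time. The balls are taken disjoint, and so small that a forward $Y$-orbit contained in $V_\sigma$ converges to the continuation of $\sigma$.

\begin{Claim}
Let $Y_n\to X$, and let $p_n$ be a regular point of $Y_n$. Assume one of the following:
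\begin{itemize}
\item[\rm(i)] $Y_n=X$ and $p_n\in\Lambda$;
\item[\rm(ii)] $p_n$ lies on a forward $Y_n$-orbit which starts outside $\bigcup V_\sigma$ and stays in the $\frac1n$-neighborhood of $\Lambda$.
\end{itemize}
Then any accumulation point $[v]$ of $[Y_n(p_n)]$ belongs to $\wh\Lambda$.
\end{Claim}
\begin{proof}
Pass to a convergent subsequence. The point $\theta[v]$ is in $\Lambda$, and the conclusion is clear if it is regular. So let it be a singularity $\sigma$, and suppose that $v\notin E^*_\sigma$.

Assume that $\sigma$ has type $+$. For some $\tau>0$, the vector $D\varphi^X_{-\tau}v$ is interior to $C_\sigma$. For $n$ large, the velocity at $\varphi^{Y_n}_{-\tau}(p_n)$ is then in $C_\sigma$. Going further backward, and while the orbit is in $V_\sigma$, the velocity stays in $C_\sigma$ and grows exponentially. So the backward orbit of $p_n$ reaches $\partial V_\sigma$, first at a point $q_n=\varphi^{Y_n}_{-t_n}(p_n)$. Since $p_n\to\sigma$, we have $t_n\to\infty$.

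In both cases (i) and (ii), $d(q_n,\Lambda)\le\frac1n$. An accumulation point $q$ of $(q_n)$ thus lies in $\Lambda\cap\partial V_\sigma$. Its forward orbit stays in $V_\sigma$, with velocity in $C_\sigma$. So it converges to $\sigma$ at least as fast as $e^{\rho t}$. This means that $q\in W^{ss}(\sigma)\setminus\{\sigma\}$, contrary to the definition of type $+$.

If $\sigma$ has type $-$, then $W^{uu}(\sigma)\cap\Lambda=\{\sigma\}$ by (H2). The same argument, applied to the forward orbit of $p_n$, gives a point of $\Lambda$ in $W^{uu}(\sigma)\setminus\{\sigma\}$. This is again a contradiction.
\end{proof}

Since the sets $Z_\sigma$ are compact, case (i) shows that $\wh\Lambda$ is compact. Let $\wh U$ be a neighborhood of $\wh\Lambda$. By case (ii) there are $U$ and $\cU$ such that, for $Y\in\cU$, any forward orbit which is contained in $U$ and starts outside $\bigcup V_\sigma$ lifts into $\wh U$. If $x\in\cB(Y,U)$, its orbit is eventually in $U$. As it does not converge to a singularity, it is outside $\bigcup V_\sigma$ at arbitrarily large times. Hence its lift is eventually in $\wh U$. \qed

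\begin{thebibliography}{CWYZ}\small

\bibitem[ABV]{ABV} J. Alves, C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding. \emph{Invent. Math.} 140 (2000).

\bibitem[A]{A} V. Ara\'ujo, Finitely many physical measures for sectional-hyperbolic attracting sets and statistical stability. \emph{Ergodic Theory Dynam. Systems} 41 (2021).

\bibitem[APPV]{APPV} V. Ara\'ujo, M. J. Pacifico, E. Pujals and M. Viana, Singular-hyperbolic attractors are chaotic. \emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem[BP]{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}. Cambridge University Press, 2007.

\bibitem[BdL]{BdL} C. Bonatti and A. da Luz, Star flows and multisingular hyperbolicity. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[BV]{BV} C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly contracting. \emph{Israel J. Math.} 115 (2000).

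\bibitem[BR]{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows. \emph{Invent. Math.} 29 (1975).

\bibitem[Br]{Br} A. Brown, Smoothness of stable holonomies inside center-stable manifolds. \emph{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem[Bu]{Bu} D. Burguet, Entropy of physical measures for $C^\infty$ dynamical systems. \emph{Comm. Math. Phys.} 375 (2020).

\bibitem[CCE]{CCE} E. Catsigeras, M. Cerminara and H. Enrich, The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting. \emph{Ergodic Theory Dynam. Systems} 35 (2015).

\bibitem[CE]{CE} E. Catsigeras and H. Enrich, SRB-like measures for $C^0$ dynamics. \emph{Bull. Pol. Acad. Sci. Math.} 59 (2011).

\bibitem[CLYZ]{CLYZ} S. Crovisier, A. da Luz, D. Yang and J. Zhang, On the notions of singular domination and (multi-)singular hyperbolicity. \emph{Sci. China Math.} 63 (2020).

\bibitem[CWYZ]{CWYZ} S. Crovisier, X. Wang, D. Yang and J. Zhang, On physical measures of multi-singular hyperbolic vector fields. arXiv:2305.03910.

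\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors. \emph{Comm. Math. Phys.} 375 (2020).

\bibitem[dL]{dL} A. da Luz, Star flows with singularities of different indices. Preprint (2018).

\bibitem[GY]{GY} S. Gan and D. Yang, Morse-Smale systems and horseshoes for three dimensional singular flows. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I. \emph{Ann. of Math.} 122 (1985).

\bibitem[LeY]{LeY} R. Leplaideur and D. Yang, SRB measures for higher dimensional singular partially hyperbolic attractors. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem[LGW]{LGW} M. Li, S. Gan and L. Wen, Robustly transitive singular sets via approach of an extended linear Poincar\'e flow. \emph{Discrete Contin. Dyn. Syst.} 13 (2005).

\bibitem[LL]{LL} M. Li and X. Liu, Thermodynamic formalism for singular flows. arXiv:2604.26936.

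\bibitem[L]{L} S. Liao, On $(\eta,d)$-contractible orbits of vector fields. \emph{Systems Sci. Math. Sci.} 2 (1989).

\bibitem[MPP]{MPP} C. Morales, M. J. Pacifico and E. Pujals, Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers. \emph{Ann. of Math.} 160 (2004).

\bibitem[PYY]{PYY} M. J. Pacifico, F. Yang and J. Yang, An ergodic spectral decomposition theorem for singular star flows. arXiv:2506.19989.

\bibitem[PYYZ]{PYYZ} M. J. Pacifico, F. Yang, J. Yang and R. Zheng, Komuro expansivity and periodic orbit growth for multi-singular hyperbolic flows. arXiv:2608.02186.

\bibitem[PS]{PS} C. Pugh and M. Shub, Ergodic attractors. \emph{Trans. Amer. Math. Soc.} 312 (1989).

\bibitem[RRW]{RRW} E. Rego, C. Rojas and X. Wen, Rescaled topological entropy. arXiv:2506.02383.

\bibitem[R]{R} D. Ruelle, An inequality for the entropy of differentiable maps. \emph{Bol. Soc. Brasil. Mat.} 9 (1978).

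\bibitem[T]{T} F. Takens, Heteroclinic attractors: time averages and moduli of topological conjugacy. \emph{Bol. Soc. Brasil. Mat.} 25 (1994).

\bibitem[WW]{WW} X. Wen and L. Wen, A rescaled expansiveness for flows. \emph{Trans. Amer. Math. Soc.} 371 (2019).

\bibitem[ZW]{ZW} M. Zhao and X. Wen, Topological and metric pressure for singular flows. arXiv:2510.27216.

\end{thebibliography}

\end{document}
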